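# Uniqueness of positive solutions and the optimal mass range for stable local minimizers of NLS with partial confinement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $-\Delta u+\sum_j m_j^2x_j^2\,u+\omega u=u^p$ has a unique positive finite-energy solution up to the free translations, and that this solution is nondegenerate. This holds for every full or partial harmonic trap, every $\omega>-\sum_j m_j$ and every energy-subcritical $p\ge2$. As a consequence, the small-mass existence and stability theorem of Bellazzini, Boussaïd, Jeanjean and Visciglia extends to the optimal range of masses, and all local minimizers of the energy are classified. The proof uses the FKG inequality in place of Sturm oscillation theory.

## 1. Introduction

Bellazzini, Boussaïd, Jeanjean and Visciglia [BBJV] studied

$$i\partial_t\psi+\Delta\psi-(x_1^2+x_2^2)\psi+|\psi|^{p-1}\psi=0,\qquad x\in\mathbb R^3,\quad 7/3\le p<5. \tag{1.1}$$

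Its standing waves $e^{i\omega t}u$ solve a special case of

$$-\Delta u+Vu+\omega u=|u|^{p-1}u\quad\text{in }\mathbb R^N,\qquad V(x)=\sum_{j=1}^Nm_j^2x_j^2,\quad m_j\ge0. \tag{1.2}$$

We call $x_j$ a *free* variable if $m_j=0$. Let $X=\{u\in H^1(\mathbb R^N;\mathbb R):\int Vu^2<\infty\}$, with complexification $X_{\mathbb C}$. Solutions are always taken in these spaces. Put

$$E(u)=\frac12\int\big(|\nabla u|^2+V|u|^2\big)-\frac1{p+1}\int|u|^{p+1},\qquad S_r=\{u\in X_{\mathbb C}:\|u\|_2=r\}.$$

A set $\mathcal M\subset X_{\mathbb C}$ is *stable* if for each $\varepsilon>0$ there is $\delta>0$ such that solutions of (1.1) starting within $\delta$ of $\mathcal M$ are global and stay within $\varepsilon$ of $\mathcal M$.

### Known results

The main theorem of [BBJV] gives a stable set of local minimizers of $E|_{S_r}$ for sufficiently small $r$. Later work includes the following.

- For $p=3$ and small mass, Hong and Jin [HJ] proved that the minimizer is unique up to symmetries, so that its orbit is stable.
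- Wei and Wu [WW] and Song and Hajaiej [SH] found a second positive solution for small mass. Jeanjean and Song [JS] constructed a mountain-pass solution by a non-perturbative method.
- Least-action solutions are unique and nondegenerate for $\omega$ near $-2$ and for large $\omega$ [SH]. Zhong [Z] proved uniqueness and nondegeneracy among all positive solutions in these two regimes. The same paper decides stability there for non-critical powers, and joins the two regimes by a continuum of solutions.
- Chen, Wang, Zhang and Zhong [CWZZ] proved symmetry of positive solutions. They list uniqueness and nondegeneracy at general frequency as an open problem [CWZZ, Remark 1.4].

To my knowledge, uniqueness for (1.2) at all frequencies was known only when the problem reduces to an ODE, that is, for $V=0$ [K] and $V=c|x|^2$ [HO].

### New results

**Theorem 1.** *Let $N\ge1$, $p\ge2$, $(N-2)p<N+2$ and $\omega>-\sum_jm_j$.*

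*(a) Equation (1.2) has exactly one positive solution up to translations in the free variables. Denote by $Q_\omega$ the translate that is even in every variable.*

*(b) The operator $-\Delta+V+\omega-pQ_\omega^{p-1}$ has exactly one negative eigenvalue. Its kernel is $\operatorname{span}\{\partial_jQ_\omega:m_j=0\}$.*

*(c) The map $\omega\mapsto Q_\omega\in X$ is $C^1$, and it is real analytic if $p$ is an integer. If $V\not\equiv0$ and $p\le1+4/N$, then $M(\omega):=\|Q_\omega\|_2^2$ satisfies $M'>0$.*

For (1.1), define

$$r_*=\sup_{\omega>-2}\|Q_\omega\|_2,\qquad \mathcal O_\omega=\{e^{i\theta}Q_\omega(x_1,x_2,x_3-k):\theta,k\in\mathbb R\}.$$

Call $r$ *exceptional* if $M\equiv r^2$ on some nontrivial interval. There are at most countably many such $r$. Let $R$ be the positive radial $H^1$ solution of $-\Delta R+R=R^p$.

**Theorem 2.** *Consider (1.1) with $7/3\le p<5$. Then $r_*<\infty$, and the following hold.*

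*(a) For every $r\in(0,r_*)$, $E|_{S_r}$ has a nonempty stable set of local minimizers, compact up to translations in $x_3$. For $r>r_*$, $E|_{S_r}$ has no local minimizer, and $S_r$ contains no positive solution of (1.2) for any $\omega\in\mathbb R$.*

*(b) The local minimizers of $E|_{S_r}$ are exactly the elements of the orbits $\mathcal O_\omega$ for which $\omega$ is a local minimum point of $s\mapsto\int_0^s(M-r^2)$.*

*(c) If $r$ is not exceptional, each of these orbits is stable by itself. If $p\in\{7/3,3,4\}$, no $r$ is exceptional, and local minimizers exist if and only if $r<r_*$.*

*(d) If $p>7/3$, then $S_r$ contains at least two positive solutions with different frequencies for $r<r_*$, and at least one for $r=r_*$. If $p=7/3$, then $r_*=\|R\|_2$, and for $r<r_*$ the positive solution on $S_r$ is unique up to translation.*

We do not treat $1<p<2$ in Theorem 1, and we do not prove that $M$ has only one critical point when $p>7/3$.

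### Method

We show that every positive solution is log-supermodular in $(|x_1|,\dots,|x_N|)$. The FKG inequality and the scaling identity then give nondegeneracy of solutions of Morse index one. Their uniqueness follows by continuation, in the spirit of [FL]. Solutions of higher index are excluded by an order structure for the nonlinear heat flow.

Several ingredients are borrowed. Monotone second eigenfunctions are a familiar tool for Glauber dynamics [N]. Section 5 uses threshold solutions (see [QS]) and Giga's rescaling argument [G]. Section 7 follows the stability arguments of [CL] and [S].

## 2. Preliminaries

Until Section 7 we assume the hypotheses of Theorem 1. Set

$$A=A_\omega=-\Delta+V+\omega,\qquad \kappa=\omega+\sum_jm_j>0,\qquad J=J_\omega=E+\tfrac\omega2\|\cdot\|_2^2 .$$

Then $A\ge\kappa$, and $\|f\|_A=\langle Af,f\rangle^{1/2}$ is an equivalent norm on $X$. Let

$$\sigma=\sigma(\omega)=\inf_{f\ne0}\frac{\|f\|_A^2}{\|f\|_{p+1}^2}>0.$$

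Every positive solution satisfies $\|u\|_A^2=\int u^{p+1}\ge\sigma^{(p+1)/(p-1)}$. For such a solution write

$$L=A-pu^{p-1},\qquad L_-=A-u^{p-1}.$$

The *index* of $u$ is the number of negative eigenvalues of $L$, counted with multiplicity. It is at least one, because $\langle Lu,u\rangle<0$.

We use the following standard facts. Positive solutions are smooth and tend to $0$ at infinity. Hence $L$ and $L_-$ have essential spectrum in $[\kappa,\infty)$, and $L_-\ge0$ has kernel spanned by $u$. By Agmon's estimate and interior elliptic estimates, $u$ and the eigenfunctions of $L$ below $\kappa$ decay exponentially, as do their $H^3$ norms on unit balls. This justifies the pairings below.

Let $\Omega=(0,\infty)^N$, ordered coordinatewise. *Even* means even in every variable. *Increasing* means even and nondecreasing in each variable on $\Omega$, and *decreasing* is defined likewise. Subscripts $j,k$ on functions denote partial derivatives.

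**Lemma 2.1.** *(a) An $H^1$-bounded sequence of nonnegative decreasing functions is precompact in $L^{p+1}$.*

*(b) A minimizing sequence for $\sigma$ in $X_{\mathbb C}$ with $\|f_n\|_{p+1}=1$ is precompact up to free translations. Every minimizer is a complex multiple of a positive solution of index one.*

*Proof.* Let $f$ range over a bounded subset of $H^1$, and let $\Sigma$ be a union of unit lattice cubes $K$. Summing the Sobolev inequality over the cubes and interpolating gives, for some $\theta>0$,

$$\int_\Sigma|f|^{p+1}\le C\sup_{K\subset\Sigma}\|f\|_{L^2(K)}^\theta. \tag{2.1}$$

(a) If $f\ge0$ is decreasing, then $\int_{k+[0,1]^N}f^2\le\|f\|_2^2/\prod_j(1+k_j)$ for $k\in\mathbb N_0^N$. So the $L^{p+1}$ tails are uniformly small, and Rellich's theorem applies.

(b) By (2.1) there are cubes $K_n$ with $\|f_n\|_{L^2(K_n)}\ge c>0$. They stay bounded in the confined directions, because $\int V|f_n|^2$ is bounded. After free translations, a subsequence converges weakly and a.e. to some $f\neq0$. With $a=\|f\|_{p+1}^{p+1}\in(0,1]$, the Brezis–Lieb lemma gives

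$$\sigma=\|f\|_A^2+\lim\|f_n-f\|_A^2\ge\sigma\big(a^{2/(p+1)}+(1-a)^{2/(p+1)}\big).$$

Thus $a=1$ and $f_n\to f$.

If $f$ is a minimizer, so is $|f|$, and a multiple $u$ of $|f|$ is a positive solution. The Euler–Lagrange equation of $f$ reads $L_-f=0$, so $f\in\mathbb Cu$. The second variation gives $L\ge0$ on $\{u^p\}^\perp$, so $u$ has index one. ∎

Writing $v_n=A_{\omega_n}^{-1}(v_n^p+o(1))$, we obtain from part (a):

**(C)** If $v_n\ge0$ are decreasing and bounded in $X$, $\omega_n\to\omega$, and $A_{\omega_n}v_n-v_n^p\to0$ in $L^2$, then a subsequence converges in $X$ to $0$ or to an even positive solution.

**Lemma 2.2.** *Every positive solution is even after a free translation. An even positive solution satisfies $u_j<0$ on $H_j:=\{x_j>0\}$.*

*Proof.* We use moving planes [GNN]. Fix $j$ and $s\in\mathbb R$, with $s\ge0$ if $m_j>0$. Let $u^{(s)}$ be the reflection of $u$ in $\{x_j=s\}$ and put $w^{(s)}=u-u^{(s)}$. On $\{x_j>s\}$,

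$$Aw^{(s)}=u^p-(u^{(s)})^p-4m_j^2s(x_j-s)u^{(s)}. \tag{2.2}$$

Testing with the positive part of $w^{(s)}$ shows that $w^{(s)}\le0$ on $\{x_j>s\}$ whenever

$$p\,\|u\|_{L^{p+1}(\{x_j>s,\ w^{(s)}>0\})}^{p-1}<\sigma .$$

This holds for large $s$. Let $s_0$ be the infimum of the admissible $s$ such that $w^{(s')}\le0$ on $\{x_j>s'\}$ for all $s'\ge s$. It is finite because $u\in L^2$.

If $w^{(s_0)}\not\equiv0$, the strong maximum principle gives $w^{(s_0)}<0$ on $\{x_j>s_0\}$. The smallness condition then holds for all $s$ near $s_0$. Hence either $w^{(s_0)}\equiv0$, or $m_j>0$ and $s_0=0$.

If $m_j=0$, this gives a plane of symmetry. If $m_j>0$, then (2.2) gives $s_0=0$ in both cases, and reversing the direction gives evenness in $x_j$. A nonzero $L^2$ function cannot have two parallel planes of symmetry. So $w^{(s)}\not\equiv0$ for $s>s_0$, and Hopf's lemma gives $u_j<0$ on $\{x_j=s\}$. ∎

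From now on, $u$ denotes an even positive solution. Differentiating (1.2) gives, for $j\ne k$,

$$Lu_j=-V_ju,\qquad Lu_{jk}=p(p-1)u^{p-2}u_ju_k-V_ju_k-V_ku_j. \tag{2.3}$$

**Lemma 2.3.** *(a) If $f\in X\setminus\{0\}$ vanishes outside $H_j$, then $\langle Lf,f\rangle\ge0$. Equality holds only if $m_j=0$ and $f$ is a multiple of $u_j\mathbf 1_{H_j}$.*

*(b) Let either $\Sigma=H_j$ and $\lambda<0$, or $\Sigma=H_j\cap H_k$ with $j\ne k$ and $\lambda\le0$. If $\zeta\in X$ vanishes on $\partial\Sigma$ and $(L-\lambda)\zeta\ge0$ in $\Sigma$, then $\zeta\ge0$ in $\Sigma$.*

*(c) For $j\ne k$, $u_{jk}\ge0$ on $H_j\cap H_k$.*

*Proof.* (a) Suppose the bottom $\mu$ of the Dirichlet spectrum of $L$ on $H_j$ is at most $0$. Then it is a simple eigenvalue with a positive eigenfunction $\varphi$. By (2.3), $\mu\int_{H_j}\varphi|u_j|=\int_{H_j}\varphi V_ju\ge0$. Hence $\mu=0=m_j$, and $\varphi$ is a multiple of $u_j$.

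(b) Test with the negative part of $\zeta\mathbf 1_\Sigma$ and use (a). In the second case, note that $u_j$ does not vanish on $H_j\setminus\Sigma$.

(c) This follows from (2.3) and (b). ∎

Since $L$ commutes with the coordinate reflections, part (a) has two consequences. All eigenfunctions of $L$ with negative eigenvalue are even, and

$$\ker L=\operatorname{span}\{u_j:m_j=0\}\oplus\{\text{even elements of }\ker L\}. \tag{2.4}$$

Finally, the equation and its behaviour under scaling give

$$Lu=-(p-1)u^p,\qquad L\Big(x\cdot\nabla u+\frac{2u}{p-1}\Big)=-2(\omega+2V)u. \tag{2.5}$$

Pairing the second identity with $u$ yields

$$\int(\omega+2V)u^2=\gamma\int u^{p+1},\qquad \gamma=1-\frac{N(p-1)}{2(p+1)}. \tag{2.6}$$

Subcriticality of $p$ means exactly that $\gamma>0$.

## 3. Total positivity

An even function $f$ is *supermodular* if

$$f(x\vee y)+f(x\wedge y)\ge f(x)+f(y)\qquad(x,y\in\Omega),$$

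where $\vee$ and $\wedge$ are the coordinatewise maximum and minimum. Equivalently, its mixed second differences in each pair of distinct variables are nonnegative on $\Omega$. For $f\in C^2$ this means $f_{jk}\ge0$ on $\Omega$ for $j\ne k$.

A positive function is *MTP$_2$* if its logarithm is supermodular. We use the same term for functions on $\Omega\times\Omega$. The following facts hold whenever the integrals converge; see [FKG] and [KR, Sections 3–4].

- **(T1)** Products and marginals of MTP$_2$ functions are MTP$_2$.
- **(T2)** If $F(x,y)$ is MTP$_2$ and $g$ is increasing, then $\int F(x,y)g(y)\,dy\big/\int F(x,y)\,dy$ is increasing in $x$.
- **(FKG)** If $w$ is MTP$_2$ and $g,h$ are increasing, then $\int w\int ghw\ge\int gw\int hw$.

For equality cases we use the following observation.

**(R)** Let $f\in L^1_{\rm loc}$ be even. Let $g_*$ be even and $C^1$, with $\partial_jg_*>0$ on $\Omega$ for all $j$, and suppose $\int g_*f=0$. If $\int gf\ge0$ for every increasing $g$ with $g-g_*\in C_c^\infty$, then $f=0$.

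Indeed, if $\eta$ is the even extension of a function in $C_c^\infty(\Omega)$, then $g_*\pm\varepsilon\eta$ is increasing for small $\varepsilon$. Hence $\int\eta f=0$.

By Mehler's formula, $e^{-tA}$ has kernel

$$c(t)\prod_j\exp\big(-a_j(x_j^2+y_j^2)+b_jx_jy_j\big),\qquad a_j=\frac{m_j}{2}\coth(2m_jt),\quad b_j=\frac{m_j}{\sinh(2m_jt)}, \tag{3.1}$$

with the limiting values when $m_j=0$. In particular $0<b_j\le2a_j$ and $\|e^{-tA}\|_{L^\infty\to L^\infty}\le Ce^{-\kappa t}$.

Let $\mathcal C$ be the closed convex cone of nonnegative, decreasing, supermodular functions in $C_0\cap L^2$. By Lemmas 2.2 and 2.3(c), every even positive solution lies in $\mathcal C$.

**Lemma 3.1.** *The cone $\mathcal C$ is invariant under $e^{-tA}$ and under $f\mapsto f^q$ for $q\ge1$.*

*Proof.* For $f\in\mathcal C$ we have $f(x\wedge y)-f(x)\ge f(y)-f(x\vee y)\ge0$ and $f(x)\ge f(x\vee y)$. Since $s\mapsto s^q$ is convex and increasing, $f^q$ satisfies the same inequalities.

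By (3.1), $e^{-tA}$ is a product of one-variable operators of the form $f\mapsto e^{-\alpha x^2}(\Gamma*f)(\beta x)$, where $\Gamma$ is a centered Gaussian, $\alpha\ge0$ and $\beta>0$. Such an operator preserves positivity. It also preserves the class of nonnegative decreasing functions on $\mathbb R$.

Let it act in the variable $x_j$. The defining inequalities of $\mathcal C$ that do not involve $x_j$ are preserved by positivity. The remaining ones say that $f$ and $f|_{x_k=s}-f|_{x_k=s'}$, for $0<s<s'$, are decreasing in $x_j$. These functions are nonnegative, so this property is preserved too. ∎

Since $p\ge2$, it follows that **$u^{p-1}$ is supermodular**.

For a continuous MTP$_2$ function $\rho\in L^2$, put

$$\mathcal K_\rho=\{g\rho\in L^2: g\text{ increasing}\}.$$

This is a closed convex cone in $L^2$, and it contains both $\rho$ and $-\rho$.

**Lemma 3.2.** *Let $W(t,x)$ be bounded, continuous and supermodular in $x$. Let $T(t)$ be the solution operator of $\partial_tf+Af=Wf$. If $\rho\in L^2$ is continuous and MTP$_2$, then so is $T(t)\rho$, and $T(t)\mathcal K_\rho\subset\mathcal K_{T(t)\rho}$.*

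*Proof.* On even functions, $e^{-\tau A}$ acts through the kernel $c\prod_je^{-a_j(x_j^2+y_j^2)}\cosh(b_jx_jy_j)$ on $\Omega\times\Omega$. This kernel is MTP$_2$, because $\partial_x\partial_y\log\cosh(bxy)\ge0$ for $x,y>0$. By (T1) and (T2), both assertions hold with $e^{-\tau A}$ in place of $T(t)$. They also hold for multiplication by $e^{\tau W(s,\cdot)}$.

They therefore hold for the time-ordered products $\prod_{l=1}^n e^{\tau W(l\tau,\cdot)}e^{-\tau A}$ with $\tau=t/n$. By the Feynman–Kac formula and dominated convergence, these products applied to $f\in L^2$ converge pointwise to $T(t)f$. Since $T(t)\rho>0$, both assertions pass to the limit. ∎

**Lemma 3.3.** *Let $\rho>0$ be the first eigenfunction of $L$, with eigenvalue $\lambda_1<0$.*

*(a) The functions $u$ and $\rho$ are MTP$_2$. Moreover, $e^{-tL_-}\mathcal K_u\subset\mathcal K_u$ and $e^{-tL}\mathcal K_\rho\subset\mathcal K_\rho$.*

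*(b) Let $g$ be increasing with $gu\in L^2$, and put $\bar g=\int gu^2/\int u^2$. There is an increasing $G$ with $Gu\in D(A)$, $\int Gu^2=0$ and $L_-(Gu)=(g-\bar g)u$.*

*(c) Let $\lambda_2$ be the bottom of the spectrum of $L$ on even functions orthogonal to $\rho$. If $\lambda_2\le0$, then $\lambda_2$ has an eigenfunction in $\mathcal K_\rho$.*

*Proof.* (a) As $t\to\infty$, the functions $e^{-tL_-}e^{-|x|^2}$ and $e^{-t(L-\lambda_1)}e^{-|x|^2}$ converge to positive multiples of $u$ and $\rho$. The convergence holds in $L^2$, and hence uniformly by smoothing. Both claims now follow from Lemma 3.2 with $W=u^{p-1}$ and $W=pu^{p-1}$.

(b) The function $(g-\bar g)u$ lies in $\mathcal K_u\cap u^\perp$, and $L_-\ge c>0$ on $u^\perp$. Take $Gu=\int_0^\infty e^{-tL_-}[(g-\bar g)u]\,dt$.

(c) Since $\lambda_2<\kappa$, it is an isolated eigenvalue. Let $\Pi$ be its spectral projection in the even subspace. The functions $\rho\,\mathbf 1_{\{|x_j|>s_j\ \forall j\}}$ lie in $\mathcal K_\rho$ and span a dense subspace of the even functions. So $\Pi f\ne0$ for some $f\in\mathcal K_\rho$. Subtracting a multiple of $\rho$, we may assume $f\perp\rho$. Then $\Pi f=\lim_{t\to\infty}e^{-t(L-\lambda_2)}f\in\mathcal K_\rho$. ∎

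## 4. Solutions of index one

**Proposition 4.1.** *If $u$ has index one, then $\ker L$ contains no nonzero even function.*

*Proof.* Suppose otherwise. Then $\lambda_2=0$, and Lemma 3.3(c) gives $\phi=h\rho\ne0$ with $L\phi=0$ and $h$ increasing. By (2.5),

$$\int u^p\phi=0,\qquad\int(\omega+2V)u\phi=0. \tag{4.1}$$

Put $f=u\phi-cu^2$, where $c=\int u\phi/\int u^2$. Let $g$ be increasing with $gu\in L^2$, and take $G$ from Lemma 3.3(b). Since $L_-\phi=(p-1)u^{p-1}\phi$,

$$\int gf=\int(g-\bar g)u\phi=\langle Gu,L_-\phi\rangle=(p-1)\int Gh\,u^p\rho\ \ge0 .$$

The last step is (FKG) for the MTP$_2$ weight $u^p\rho$, together with $\int h\,u^p\rho=0$.

Now take

$$g_*=\omega+2V-\gamma u^{p-1}.$$

Because $\gamma>0$, all its partial derivatives are strictly positive on $\Omega$. By (2.6) and (4.1), $\int g_*u^2=\int g_*u\phi=0$, so $\int g_*f=0$. By (R), $f=0$, that is, $\phi=cu$. This contradicts $\phi\ne0$ and $\int u^p\phi=0$. ∎

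We next use the classical result for $V=0$. Every positive $H^1$ solution of $-\Delta v+v=v^p$ is a translate of $R$, and $\ker(-\Delta+1-pR^{p-1})=\operatorname{span}\{\partial_jR\}$. See [GNN], [K] and [CGNT, Lemma 2.1].

**Proposition 4.2.** *For each $\omega>-\sum_j m_j$ there is exactly one even positive solution $Q_\omega$ of index one. As $\omega\to\infty$,*

$$\omega^{-1/(p-1)}Q_\omega(\cdot/\sqrt\omega)\to R\quad\text{in }H^1. \tag{4.2}$$

*Proof.* Existence follows from Lemmas 2.1 and 2.2.

*Continuation.* Let $u$ be such a solution at frequency $\omega_0$. By Proposition 4.1 and the Fredholm alternative, the implicit function theorem applies to $v-A_\omega^{-1}v_+^p=0$ in the even subspace of $X$. It gives a locally unique $C^1$ curve $u_\omega$ of even positive solutions through $u$. The linearization is invertible on this subspace and varies continuously, so nearby solutions on the curve also have index one.

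Put $P(\omega)=\int u_\omega^{p+1}=\|u_\omega\|_A^2$. We have $J_\omega(u_\omega)=\frac{p-1}{2(p+1)}P$ and $\frac d{d\omega}J_\omega(u_\omega)=\frac12\|u_\omega\|_2^2$. Hence

$$P'=\frac{p+1}{p-1}\|u_\omega\|_2^2\le\frac{p+1}{p-1}\,\frac P\kappa. \tag{4.3}$$

So the curve is bounded in $X$ on any bounded interval $[\omega_0,\omega_1)$ on which it is defined. By (C), it accumulates at an even solution of frequency $\omega_1$. This solution is positive because $P$ is increasing. It has index one because the index is lower semicontinuous. The implicit function theorem at that solution extends the curve. Thus the curve of index-one solutions extends to $[\omega_0,\infty)$.

*The limit $\omega\to\infty$.* For $\omega>0$, (2.6) gives $\omega\|u_\omega\|_2^2\le\gamma P$. By (4.3), $P\le C\omega^\beta$ for large $\omega$, where

$$\beta=\gamma\,\frac{p+1}{p-1}=\frac{p+1}{p-1}-\frac N2.$$

The function $v_\omega=\omega^{-1/(p-1)}u_\omega(\cdot/\sqrt\omega)$ solves $-\Delta v+\omega^{-2}Vv+v=v^p$. Together with the Sobolev inequality, this gives

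$$0<c\le\|v_\omega\|_{H^1}^2\le\int v_\omega^{p+1}=\omega^{-\beta}P\le C.$$

By Lemma 2.1(a), subsequences converge weakly in $H^1$ and strongly in $L^{p+1}$ to an even positive solution of the limit equation, which must be $R$. The displayed inequality gives $\limsup\|v_\omega\|_{H^1}^2\le\int R^{p+1}=\|R\|_{H^1}^2$. So $v_\omega\to R$ in $H^1$.

*Uniqueness.* By local uniqueness, two different solutions at $\omega_0$ give curves that never meet. Let $v_\omega$ and $\tilde v_\omega$ be their rescalings, and put $\zeta_\omega=(v_\omega-\tilde v_\omega)/\|v_\omega-\tilde v_\omega\|_{H^1}$. Then

$$(-\Delta+\omega^{-2}V+1)\zeta_\omega=W_\omega\zeta_\omega,\qquad W_\omega\to pR^{p-1}\ \text{ in }L^{(p+1)/(p-1)}.$$

In particular $\int W_\omega\zeta_\omega^2\ge1$. A weak limit $\zeta$ of $\zeta_\omega$ therefore satisfies $p\int R^{p-1}\zeta^2\ge1$. It is a nonzero even element of $\ker(-\Delta+1-pR^{p-1})$, which is impossible. ∎

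## 5. There are no other positive solutions

**Proposition 5.1.** *$Q=Q_\omega$ is the only even positive solution.*

*Proof.* Suppose there are others. The solution $Q$ is isolated among even solutions by Proposition 4.1. So by (C) we may choose $u$ minimizing $J$ among the even positive solutions different from $Q$. By Proposition 4.2, $u$ has index at least two.

Let $L$ be the linearization at $u$. By Lemma 3.3 it has even eigenfunctions $\rho>0$ and $\phi\in\mathcal K_\rho$, with eigenvalues $\lambda_1<\lambda_2<0$. Testing the equations for $u$ and $Q$ against each other gives $\int uQ(u^{p-1}-Q^{p-1})=0$. Hence

$$Q-u\ \text{ changes sign.} \tag{5.1}$$

We will reach $Q$ from $u$ along the heat flow in two opposite directions, and show that this contradicts (5.1).

**Step 1: $u+a\rho+b\phi\in\mathcal C$ for small $|a|,|b|$.** Let $\psi\in\{\rho,\phi\}$, with eigenvalue $\lambda<0$. It suffices to prove

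$$|\psi|\le Cu,\qquad|\psi_j|\le C|u_j|,\qquad|\psi_{jk}|\le C|u_{jk}|\quad(j\ne k).$$

For large $C$ we have $(L_--\lambda)(Cu\pm\psi)=C|\lambda|u\pm(p-1)u^{p-1}\psi\ge0$. Since $(L_--\lambda)^{-1}$ preserves positivity, the first bound follows.

Put $U=pu^{p-1}-V$. On $H_j$, the first bound and (2.3) give

$$|(L-\lambda)\psi_j|=|U_j\psi|\le C(|u_j|+V_ju)\le C'(L-\lambda)(-u_j).$$

Lemma 2.3(b) gives the second bound. On $H_j\cap H_k$, the first two bounds and (2.3) give

$$\begin{aligned}|(L-\lambda)\psi_{jk}|&=|U_j\psi_k+U_k\psi_j+U_{jk}\psi|\\&\le C\big(u^{p-2}u_ju_k+V_j|u_k|+V_k|u_j|+u_{jk}\big)\le C'(L-\lambda)u_{jk}.\end{aligned}$$

Lemma 2.3(b) gives the third bound.

**Step 2: the heat flow.** Fix a sign $\varsigma\in\{1,-1\}$ and a small $\delta>0$. For $\alpha\in[0,\pi]$, let $v_\alpha$ be the maximal solution in $C_0\cap L^2$ of

$$\partial_tv+Av=v^p,\qquad v(0)=u+\delta(\varsigma\sin\alpha\;\phi-\cos\alpha\;\rho).$$

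By Step 1, $v_\alpha(0)\in\mathcal C\cap X$. Since $L$ is negative definite on $\operatorname{span}\{\rho,\phi\}$, we have $J(v_\alpha(0))<J(u)$.

The standard local theory gives continuous dependence, the comparison principle, the $L^\infty$ blow-up alternative and the identity $\frac d{dt}J(v)=-\|\partial_tv\|_2^2$. By Lemma 3.1, the Picard iterates of Duhamel's formula stay in $\mathcal C$. Hence $v_\alpha(t)\in\mathcal C$.

Let $\mathcal B$ be the set of $\alpha$ for which $v_\alpha$ is global and $\|v_\alpha(t)\|_\infty\to0$. Solutions that are small in $L^\infty$ decay to zero, because $\|e^{-tA}\|_{L^\infty\to L^\infty}\le Ce^{-\kappa t}$. So $\mathcal B$ is relatively open.

*Claim. Suppose $\alpha\notin\mathcal B$, $v_\alpha$ is global and bounded, and $J(v_\alpha(t))$ is bounded below. Then $v_\alpha(t_n)\to Q$ in $X$ for some $t_n\to\infty$.*

To prove the claim, choose $t_n\to\infty$ with $\|\partial_tv_\alpha(t_n)\|_2\to0$. The identity

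$$\tfrac{p-1}2\|v\|_A^2=(p+1)J(v)+\langle\partial_tv,v\rangle$$

shows that $v_\alpha(t_n)$ is bounded in $X$. By (C), a subsequence converges to an even nonnegative solution $w$ with $J(w)<J(u)$. By the choice of $u$, either $w=0$ or $w=Q$. If $w=0$, then $\|v_\alpha(t_n+1)\|_\infty\le C\|v_\alpha(t_n)\|_2\to0$, so $\alpha\in\mathcal B$. This proves the claim.

By comparison, $0\le v_0\le u$. If $0\notin\mathcal B$, the claim would give $Q\le u$, contradicting (5.1). So $0\in\mathcal B$. Also $v_\pi\ge u$, so $\pi\notin\mathcal B$. Let $\alpha_*>0$ be the least element of $[0,\pi]\setminus\mathcal B$.

**Step 3: the threshold solution reaches $Q$.** Let $\alpha<\alpha_*$. For large $t$ we have $\|v_\alpha(t)\|_\infty^{p-1}\le\kappa$, and hence $J(v_\alpha(t))\ge0$. Therefore

$$\int_0^\infty\|\partial_tv_\alpha\|_2^2\,dt\le J(u). \tag{5.2}$$

We show that these solutions are bounded uniformly in $t$ and in $\alpha<\alpha_*$. If not, there are $\alpha_n<\alpha_*$ and $t_n$ such that

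$$B_n:=v_{\alpha_n}(t_n,0)=\max_{t\le t_n}\|v_{\alpha_n}(t)\|_\infty\to\infty .$$

By the local theory, $\inf_n t_n>0$. Put $\varepsilon_n=B_n^{-(p-1)/2}$ and

$$w_n(s,y)=B_n^{-1}v_{\alpha_n}(t_n+\varepsilon_n^2s,\varepsilon_ny),\qquad -1\le s\le0.$$

Then $0\le w_n\le1=w_n(0,0)$ and

$$\partial_sw_n=\Delta w_n-(\varepsilon_n^4V+\varepsilon_n^2\omega)w_n+w_n^p.$$

By (5.2) and subcriticality,

$$\iint|\partial_sw_n|^2\le\varepsilon_n^{\frac4{p-1}+2-N}J(u)\to0.$$

By interior parabolic estimates, a subsequence converges locally uniformly on $(-1,0]\times\mathbb R^N$. The limit $w\ge0$ is independent of $s$ and satisfies $-\Delta w=w^p$ and $w(0)=1$. No such function exists for subcritical $p$: this is [GS] for $N\ge3$, and it is elementary for $N\le2$.

By continuous dependence, $v_{\alpha_*}$ is therefore global and bounded. It satisfies (5.2) by lower semicontinuity, so $J(v_{\alpha_*}(t))$ is bounded below. The claim gives $v_{\alpha_*}(t_n)\to Q$ in $X$ for some $t_n\to\infty$. The convergence is also pointwise on $\Omega$, because these functions are monotone and $Q$ is continuous.

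**Step 4: the contradiction.** The difference $z=\varsigma(v_{\alpha_*}-u)$ solves $\partial_tz+Az=Wz$, where

$$W=p\int_0^1\big(sv_{\alpha_*}+(1-s)u\big)^{p-1}ds.$$

By Lemma 3.1, $W(t,\cdot)$ is supermodular. Since $z(0)\in\mathcal K_\rho$, Lemma 3.2 shows that $z(t)$ is an increasing function times a positive function. Let $t=t_n\to\infty$. It follows that there are no points $x\le y$ in $\Omega$ with

$$\varsigma(Q-u)(x)>0>\varsigma(Q-u)(y).$$

This holds for both signs $\varsigma$. So $Q-u$ never takes strictly opposite signs at two comparable points of $\Omega$.

By (5.1), there are $x,y\in\Omega$ with $(Q-u)(x)>0>(Q-u)(y)$. Every point above $x\vee y$ is comparable with both, so $Q-u$ vanishes at all such points. But $Q-u$ solves a linear Schrödinger equation with a locally bounded potential. Unique continuation gives $Q=u$, a contradiction. ∎

## 6. End of the proof of Theorem 1

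Part (a) follows from Lemma 2.2 and Propositions 4.2 and 5.1. Part (b) follows from (2.4) and Propositions 4.1 and 4.2. The implicit function theorem gives the $C^1$ dependence on $\omega$. For integer $p$, its analytic version applied to $v-A_\omega^{-1}v^p=0$ gives analyticity.

It remains to prove the monotonicity of $M$. Let $V\not\equiv0$, $u=Q_\omega$ and $\nu(\omega)=\int Vu^2/M(\omega)$. We first show that $\nu'<0$.

By Lemma 3.3(a) and Trotter's formula for $L=L_--(p-1)u^{p-1}$, the semigroup $e^{-tL}$ preserves the cone $\{gu\in L^2: g\ge0\text{ decreasing}\}$. Since $\rho$ is a positive multiple of $\lim_{t\to\infty} e^{-t(L-\lambda_1)}u$, the ratio $\rho/u$ is decreasing. Equivalently, $u\in\mathcal K_\rho$.

Let $\phi=-\partial_\omega Q_\omega$. Then $L\phi=u$, and pairing with $u$ gives $(p-1)\int u^p\phi=-M<0$. Write $u=c\rho+f$ with $f\in\mathcal K_\rho\cap\rho^\perp$. Since $\lambda_2>0$,

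$$\phi=\frac{c}{\lambda_1}\rho+\int_0^\infty e^{-tL}f\,dt\in\mathcal K_\rho .$$

Take $G$ from Lemma 3.3(b) with $g=V$. It is nonzero because $V$ is not constant. By (FKG) for the weight $u^2$, we have $\int gGu^2\ge0$ for every bounded increasing $g$. The function $g_*=-u^{p-1}(\rho/u)$ is bounded and has strictly positive partial derivatives on $\Omega$. By (R), $\int g_*Gu^2>0$, that is, $\int Gu^p\rho<0$.

Now $L_-\phi=(p-1)u^{p-1}\phi+u$ and $\int Gu^2=0$. So (FKG) for the weight $u^p\rho$ gives

$$-\frac M2\nu'=\int(V-\nu)u\phi=(p-1)\int Gu^p\phi\ge(p-1)\frac{\int Gu^p\rho\,\int u^p\phi}{\int u^p\rho}>0 .$$

Finally, (2.6) reads $(\omega+2\nu)M=\gamma P>0$. Differentiating and using (4.3),

$$(\omega+2\nu)M'=\Big(\frac2{p-1}-\frac N2-2\nu'\Big)M.$$

The right side is positive when $p\le1+4/N$. ∎

## 7. Proof of Theorem 2

Now $N=3$, $V=x_1^2+x_2^2$ and $\kappa=\omega+2$. Equation (1.1) is locally well posed in $X_{\mathbb C}$, conserves mass and energy, and solutions bounded in $X_{\mathbb C}$ are global [ACD].

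**The mass curve.** Fix $\chi\in C_c^\infty(\mathbb R)$ with $\chi(0)=1$, and let $f_\varepsilon=e^{-(x_1^2+x_2^2)/2}\chi(\varepsilon x_3)$. For every $\omega\in\mathbb R$,

$$\langle Af_\varepsilon,f_\varepsilon\rangle=\pi\big(\kappa\varepsilon^{-1}\|\chi\|_2^2+\varepsilon\|\chi'\|_2^2\big).$$

If $u$ is a positive solution, then $A-u^{p-1}\ge0$. Testing this with $f_\varepsilon$ and letting $\varepsilon\to0$ forces $\omega>-2$. By Theorem 1, every positive solution is therefore a translate of some $Q_\omega$.

Taking $\varepsilon=\sqrt\kappa$ gives $\sigma(\omega)\le C\kappa^{(p+3)/(2(p+1))}$. Since $Q_\omega$ attains $\sigma(\omega)$,

$$\kappa M(\omega)\le P(\omega)=\sigma(\omega)^{\frac{p+1}{p-1}}\le C\kappa^{\frac{p+3}{2(p-1)}}.$$

Because $p<5$, both $M$ and $P$ tend to $0$ as $\omega\to-2$. As $\omega\to\infty$, (4.2) gives $P\to\infty$ and

$$M(\omega)=\omega^{\frac2{p-1}-\frac32}\big(\|R\|_2^2+o(1)\big).$$

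For $p>7/3$, the continuous function $M$ thus tends to zero at both ends. For $p=7/3$, it increases strictly from $0$ to $\|R\|_2^2$ by Theorem 1(c). This proves $r_*<\infty$, part (d), and the absence of positive solutions for $r>r_*$.

**Reduction to one variable.** Fix $r>0$ and put

$$D(\omega)=J_\omega(Q_\omega)-\tfrac12\omega r^2,\qquad\text{so that}\qquad D'=\tfrac12(M-r^2).$$

By (4.3), $P$ is an increasing homeomorphism from $(-2,\infty)$ onto $(0,\infty)$. For $f\ne0$, define $\omega(f)$ by $P(\omega(f))=\int|f|^{p+1}$. Since $Q_{\omega(f)}$ attains $\sigma(\omega(f))$, we have $J_{\omega(f)}(f)\ge J_{\omega(f)}(Q_{\omega(f)})$. That is,

$$E(f)+\tfrac12\omega(f)\big(\|f\|_2^2-r^2\big)\ge D(\omega(f)). \tag{7.1}$$

Also, $t\mapsto J_s(tQ_s)$ is maximal at $t=1$. Hence

$$E\big(rQ_s/\|Q_s\|_2\big)\le D(s)\qquad(s>-2). \tag{7.2}$$

**Proof of (b).** Let $\omega$ be a local minimum point of $D$. Then $Q_\omega\in S_r$ and $E(Q_\omega)=D(\omega)$. By (7.1) and the continuity of $\omega(\cdot)$, every element of $\mathcal O_\omega$ is a local minimizer.

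Conversely, let $f$ be a local minimizer. It solves (1.2) for some $\omega\in\mathbb R$. Whenever $\operatorname{Re}\langle f,\eta\rangle=0$, the second variation gives

$$\langle(A-|f|^{p-1})\eta,\eta\rangle\ge(p-1)\int|f|^{p-3}(\operatorname{Re}\bar f\eta)^2\ge0 .$$

Any $\eta$ satisfies this constraint after multiplication by a unimodular constant, which does not change the left side. So $A-|f|^{p-1}\ge0$, and $f$ is a ground state of this operator. Hence $f$ is a constant phase times a positive solution, and $f\in\mathcal O_\omega$. By (7.2) and local minimality, $D(s)\ge E(Q_\omega)=D(\omega)$ for $s$ near $\omega$.

**Stability.** Call $I=[a,b]\subset(-2,\infty)$ a *well* if $\mu:=\min_ID<\min\{D(a),D(b)\}$. For a well, put

$$\mathcal M_I=\bigcup\{\mathcal O_\omega:\omega\in I,\ D(\omega)=\mu\}.$$

This is a nonempty set of local minimizers, compact up to translations. We show that it is stable.

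Let $\psi_n$ be solutions of (1.1) with $\operatorname{dist}(\psi_n(0),\mathcal M_I)\to0$. Their conserved energies and masses tend to $\mu$ and $r^2$. By (7.1), $D(\omega(\psi_n(t)))\le\mu+o(1)$, uniformly for as long as $\omega(\psi_n(t))\in I$. For large $n$, the continuous function $t\mapsto\omega(\psi_n(t))$ starts in the interior of $I$, and so it never reaches $a$ or $b$. Thus $\psi_n$ is bounded in $L^{p+1}$, hence in $X_{\mathbb C}$, and it is global.

Let $t_n$ be arbitrary times. Along a subsequence, $\omega(\psi_n(t_n))\to\bar\omega\in I$ with $D(\bar\omega)=\mu$. Then

$$\int|\psi_n(t_n)|^{p+1}\to P(\bar\omega),\qquad J_{\bar\omega}(\psi_n(t_n))\to J_{\bar\omega}(Q_{\bar\omega}).$$

So $\psi_n(t_n)$ is a minimizing sequence for $\sigma(\bar\omega)$. By Lemma 2.1(b) and Theorem 1, its distance to $\mathcal O_{\bar\omega}\subset\mathcal M_I$ tends to zero. This proves stability.

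**Proof of (a).** If $r<r_*$, choose $b$ with $M(b)>r^2$, and then $a<b$ with $M(a)<r^2$. Then $D'(a)<0<D'(b)$, so $[a,b]$ is a well. If $r>r_*$, then $D'<0$ everywhere, and (b) excludes local minimizers.

**Proof of (c).** If $r$ is not exceptional, $D$ is not constant on any interval. So each local minimum point $\omega$ lies in arbitrarily short wells $I$ with $\min_ID=D(\omega)$. The stable sets $\mathcal M_I$ contain $\mathcal O_\omega$. By continuity of $s\mapsto Q_s$, they lie in arbitrarily small neighbourhoods of it. Hence $\mathcal O_\omega$ is stable.

For $p=7/3$, $M$ is strictly increasing. For $p=3$ and $p=4$, it is analytic and nonconstant. In these cases no $r$ is exceptional. In particular $D$ is strictly decreasing when $r=r_*$, so $S_{r_*}$ contains no local minimizer. ∎
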